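\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\rt}{\rho^{\rm TF}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title{The atomic shell model, uniformly in the nuclear charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For exact ground states of neutral atoms we show that, in every angular momentum channel, the $k$-th Thomas-Fermi subshell from the top is full up to a fraction $C/k$, where $C$ does not depend on the nuclear charge $Z$. We also show that Fermi's formula gives the number of electrons in every single channel up to $O(\log Z)$ subshells.
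\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The shell model describes an atom as a core of closed subshells of one central potential, surrounded by a few valence subshells. To make mathematical sense of this picture is Problem 11 on Simon's list \cite{Simon}. A precise version is the following question. In the true ground state, are all subshells of a given angular momentum almost full, apart from a number that stays bounded as the nuclear charge $Z$ grows? We show that the answer is yes.

Earlier results concern either the deep core or averages over many subshells. Lieb and Simon \cite{LS} proved that Thomas-Fermi theory gives the density at distance $Z^{-1/3}$ from the nucleus. Iantchenko, Lieb and Siedentop \cite{ILS} identified the hydrogenic shells at distance $Z^{-1}$, and Friesecke and Goddard \cite{FG} treated ions with at most ten electrons as $Z\to\infty$. Bach \cite{Bach} showed that the density matrix $\gamma$ of the ground state satisfies $\Tr\gamma(1-\gamma)=o(Z)$. Closest to our question is the work of Bjerg, Fournais, Hearnshaw and Solovej \cite{BFHS}, who showed that the limiting distribution of angular momenta on the scale $Z^{1/3}$ is the one predicted by Fermi \cite{Fermi}, and not that of Madelung's rule. The outer shells have binding energies of order one, far below the precision to which the total energy is known \cite{FS}. They were studied for the Thomas-Fermi mean-field operator in \cite{BS}. For the true atom, uniform bounds on the radius, the ionization energy and the excess charge were recently obtained in \cite{OAI}.

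We consider, for an integer $Z\geq1$, the operator
\[
H_N=\sum_{i=1}^N\Big(-\Delta_i-\frac{Z}{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}
\]
on $\bigwedge^NL^2(\R^3;\C^2)$. Let $\Psi$ be any normalized ground state of $H_Z$. Let $\Phi$ be the Thomas-Fermi potential of the neutral atom and put
\[
h=-\Delta-\Phi,\qquad h_\ell=-\frac{d^2}{dt^2}+\frac{\ell(\ell+1)}{t^2}-\Phi(t).
\]
Thus $h_\ell$ is the part of $h$ with angular momentum $\ell$, acting on $L^2(\R_+)$. It has finitely many negative eigenvalues. We number them \emph{from the top}, $0>-\lambda_{1,\ell}>-\lambda_{2,\ell}>\dots$, and call the normalized eigenfunctions $f_{k,\ell}$.

A function $u\in L^2(\R_+)$ generates a subshell of $2(2\ell+1)$ orbitals $g$, namely $|x|^{-1}u(|x|)Y_{\ell m}(x/|x|)$ with spin up or down. Writing $\Av$ for the average over these orbitals, we define an operator $0\leq\gamma_\ell\leq1$ on $L^2(\R_+)$ by
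\[
(u,\gamma_\ell u)=\Av\|a(g)\Psi\|^2,\quad\text{so that}\quad (u,(1-\gamma_\ell)u)=\Av\|a^*(g)\Psi\|^2 .
\]
For normalized $u$ the first number is the filled fraction of the subshell. Our first result is the following.

\begin{theorem}[Closed subshells]\label{shell}
There is a universal constant $C$ such that for all $Z$, all ground states $\Psi$, and all $\ell$ and $k$,
\[
(f_{k,\ell},\gamma_\ell f_{k,\ell})\geq1-\frac Ck .
\]
\end{theorem}

So in each channel at most $C/\eps$ of the bound subshells miss more than a fraction $\eps$ of their electrons, however heavy the atom. The theorem does not describe how these last subshells are filled, and we do not compute $C$.

\subsection{Notation}

The letters $C,c$ denote positive universal constants. We write $A\lesssim B$ for $A\leq CB$, and $A\asymp B$ if also $B\lesssim A$. For charge distributions we set
\[
V_f=f*|x|^{-1},\qquad\langle f,g\rangle=\int fV_g,\qquad\|f\|_C^2=\langle f,f\rangle=\tfrac1{4\pi}\|\nabla V_f\|_2^2 .
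\]
We fix a smooth radial $\theta$ with $0\leq\theta\leq1$, $\theta=0$ for $|x|\leq1$ and $\theta=1$ for $|x|\geq2$, and put $\theta_r=\theta(\cdot/r)$.

Let $H=\bigoplus_NH_N$ on Fock space, $E(N)=\inf\operatorname{spec}H_N$ and $E_*=\inf_NE(N)$. A \emph{state} is a normalized $\psi$ in the form domain of $H_N$ for some $N\leq Z+1$. We put
\[
\delta(\psi)=(\psi,H\psi)-E_*\geq0,\qquad D_r(\psi)=\max\{r^{-5},\delta(\psi)\}.
\]
The symbols $\E$, $\Var$, $\Cov$ refer to the distribution $|\psi|^2$ of the positions.

\subsection{The Thomas-Fermi atom}

The following facts are in \cite{LS}. The Thomas-Fermi density and potential are positive and radial, and
\[
\Phi=\frac Z{|x|}-V_{\rt},\qquad\rt=\frac{\Phi^{3/2}}{3\pi^2},\qquad\int\rt=Z .
\]
One has $\Phi(t)=Z^{4/3}\Phi_1(Z^{1/3}t)$, where $t\Phi_1(t)\to1$ as $t\to0$. By Teller's lemma and scaling $t^4\Phi_1(t)$ is increasing, and its limit is Sommerfeld's constant $81\pi^2$. Together with the differential equation for $\Phi$ this gives
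\[
\Phi(t)^{-1/2}\asymp(t/Z)^{1/2}+t^2,\qquad|\partial^\alpha\Phi(x)|\leq C_\alpha|x|^{-|\alpha|}\Phi(x).
\]
We put $p(V)=2V^{5/2}/(15\pi^2)$, so that $\rt=p'(\Phi)$, and $\chi=p''(\Phi)$. Then
\begin{equation}\label{nine}
2\pi|x|^2\chi(x)\leq9,\qquad 2\pi|x|^2\chi(x)\to9\quad\text{as }Z^{1/3}|x|\to\infty .
\end{equation}

\subsection{Strategy and main results}

We deduce Theorem~\ref{shell} from a bound in terms of the binding energy. The quantity
\[
\omega(\lambda,\ell)=\min\{Z,\ \lambda^{3/4}+(\ell+1)^3\}
\]
plays the role of the level spacing of $h_\ell$ at energy $-\lambda$.

\begin{theorem}[Probability of a hole]\label{hole}
If $h_\ell f=-\lambda f$ with $\lambda>0$ and $\|f\|=1$, then $(f,(1-\gamma_\ell)f)\lesssim\omega(\lambda,\ell)/\lambda$.
\end{theorem}

We also control the electrons that are not in bound orbitals of $h$. Let $P_\ell$ be the projection onto the negative spectrum of $h_\ell$. The expected number of electrons with angular momentum $\ell$ is $2(2\ell+1)\Tr\gamma_\ell$, and Fermi's prediction for $\Tr\gamma_\ell$ is
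\[
\mathcal F_\ell=\frac1\pi\int_0^\infty\Big[\Phi(t)-\frac{(\ell+\frac12)^2}{t^2}\Big]_+^{1/2}dt .
\]

\begin{theorem}[Fermi's formula in every channel]\label{fermi}
For all $Z$, $\Psi$ and $\ell$,
\[
\Tr[P_\ell(1-\gamma_\ell)]+\Tr[(1-P_\ell)\gamma_\ell]+|\Tr\gamma_\ell-\mathcal F_\ell|\lesssim\log(Z+1).
\]
\end{theorem}

For fixed $\ell$ the main term $\mathcal F_\ell$ has order $Z^{1/3}$.

At distance $r\geq Z^{-1/3}$ from the nucleus $\Phi$ has size $r^{-4}$, while the level spacing is $r^{-3}$. So we need the true potential up to a relative error $O(r)$ on every scale. To formulate this we smear an electron at $x$ to the uniform probability density $\mu_x$ on the ball $B_x$ with center $x$ and radius
\[
s(x)=10^{-2}\min\{|x|,\ (|x|/Z)^{1/2}+|x|^2,\ 1\}.
\]
The function $s$ has Lipschitz constant less than $1$. Define the random quantities
\begin{gather*}
n=\sum_i\mu_{x_i},\qquad\sigma=n-\rt,\qquad U=V_\sigma,\qquad N_r=\#\{i:|x_i|\geq r\},\\
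W_{ij}=\frac1{|x_i-x_j|}-\langle\mu_{x_i},\mu_{x_j}\rangle\geq0,\qquad W_r=\sum_{i<j,\ |x_i|,|x_j|\geq r}W_{ij}.
\end{gather*}
For random densities and potentials a bar denotes the mean and a prime the fluctuation, as in $\bar\sigma=\E\sigma$ and $\sigma'=\sigma-\bar\sigma$. Put
\[
a_r(\psi)=\int_{|x|>r}|\nabla\bar U|^2,\qquad b_r(\psi)=\E\big[\|\theta_r\sigma\|_C^2+W_r\big].
\]
The next theorem is the central estimate of the paper.

\begin{theorem}[Screening estimate]\label{main}
There is a universal $R_0\in(0,1)$ such that for all $Z$, all states $\psi$ and $0<r\leq R_0$,
\[
a_r(\psi)+b_r(\psi)+r^{-2}\,\E N_r\lesssim D_r(\psi).
\]
\end{theorem}

We prove it near the nucleus in Section~\ref{near} and propagate it outwards in Section~\ref{ext}. This induction over length scales, in which the Sommerfeld tail makes the exterior forget the errors of the interior, is the scheme developed for Hartree-Fock atoms in \cite{Sol} and \cite{DS}. From \cite{OAI} we take the ideas of treating all states with a given $\delta(\psi)$ at once and of conditioning on noisy observations. Those papers cut the atom in space. The resulting boundary error is too large for us. We instead mix the state with a free Fermi gas through a slowly varying beam splitter, a variant of localization in Fock space \cite{Lewin}.

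In Section~\ref{addremove} we insert Theorem~\ref{main} into the equations satisfied by $a(g)\Psi$ and $a^*(g)\Psi$. Theorems~\ref{shell}, \ref{hole} and \ref{fermi} are proved in Section~\ref{proofs}.

\section{Prerequisites}

\textit{The ground state energy.} We use two results on the many-body problem.

\begin{theorem}\label{energy}
For all integers $Z\geq1$,
\[
E(Z)\leq E_*+C\qquad\text{and}\qquad E(Z)\leq-\Tr[h]_--\tfrac12\|\rt\|_C^2+CZ^{5/3}.
\]
\end{theorem}

Here $[h]_-\geq0$ is the negative part of $h$. The first bound is proved in \cite{OAI}, even for $E(Z-1)$, on the way to the bound on the ionization energy; see Section 1.3 there. The kinetic energy in that paper is $-\frac12\Delta$, which only doubles all energies. The second bound is contained in the energy asymptotics of \cite{FS}; see also \cite{Ivheavy}.

\medskip
\textit{The local Weyl law.}

\begin{theorem}\label{weyl}
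Let $V,f$ be real smooth functions supported in $\{|x|\leq8\}$, with $V\geq c_0>0$ within distance $c_0$ of $\supp f$. Let $0<\hbar\leq1$, let $A=-\hbar^2\Delta-V$ on $L^2(\R^3;\C^2)$, and let $\rho$ be the density of the projection $1(A<0)$. Then
\[
\Big|\Tr(f[A]_-)-\hbar^{-3}\int fp(V)\Big|\leq\frac{C_0}\hbar,\qquad|\rho-\hbar^{-3}p'(V)|\leq\frac{C_0}{\hbar^2}\ \text{ on }\supp f,
\]
where $C_0$ depends only on $c_0$ and on bounds for $V$, $f$ and their derivatives.
\end{theorem}

For the first estimate see \cite{Sob}. For the second see \cite[Chapters 4 and 5]{Ivbook} or \cite[Section 1]{Ivloops}.

\medskip
\textit{The Coulomb norm.} Hardy's inequality $\int u^2|x|^{-2}\leq4\int|\nabla u|^2$ holds for $u\in\dot H^1(\R^3)$, also if both integrals are restricted to $\{|x|>r\}$. The Coulomb norm is dual to the norm of $\dot H^1$. Hence, with $[g]=\|g\|_\infty+2\||x|\nabla g\|_\infty$,
\begin{equation}\label{coul}
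\begin{gathered}
\|gf\|_C\leq[g]\,\|f\|_C,\qquad\|f\|_C\lesssim\||x|f\|_2,\\
\|gf\|_C\lesssim\big\|(|g|+|x||\nabla g|)\nabla V_f\big\|_2 .
\end{gathered}
\end{equation}

\textit{Smeared charges.} By Newton's theorem, for $f\geq0$,
\begin{equation}\label{newton}
0\leq V_f(x)-\langle\mu_x,f\rangle\lesssim s(x)^2\sup_{B_x}f,\qquad\|\mu_x\|_C^2\lesssim s(x)^{-1}.
\end{equation}
Consider a region on which $s\asymp s_0$. Let $\widetilde N$ be the number of electrons in it and $\widetilde W$ the sum of $W_{ij}$ over their pairs. Then, among these electrons,
\begin{equation}\label{pairs}
\#\{(i,j):B_{x_i}\cap B_{x_j}\neq\emptyset\}\lesssim\widetilde N+s_0\widetilde W .
\end{equation}
Indeed, use a grid of cubes of diameter $\frac12\min s$. The left side is at most a constant times the sum of the squared occupation numbers of the cubes, and $W_{ij}\gtrsim1/s_0$ for two electrons in the same cube.

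\medskip
\textit{Noisy observations.}

\begin{lemma}\label{obs}
Let $\psi$ be a state, let $\tau>0$, and let $G_1,\dots,G_J$ be bounded, real, symmetric Lipschitz functions of the positions. There are states $\psi_y$ and a probability measure $\pi$ with $|\psi|^2=\int|\psi_y|^2d\pi(y)$ and
\[
\int\delta(\psi_y)\,d\pi=\delta(\psi)+\frac1{4\tau^2}\sum_j\E|\nabla G_j|^2,\qquad\int\Var_{\psi_y}G_j\,d\pi\leq\tau^2 .
\]
Moreover, let $Q$ be a bounded real function with $(\E_\varphi Q)^2\leq\Lambda(d+\delta(\varphi))$ for all states $\varphi$. Then, for a single function $G$ as above,
\begin{equation}\label{cov}
\Cov(G,Q)^2\leq\Lambda\,(\Var G+\tau^2)\big(d+\delta(\psi)+\tau^{-2}\E|\nabla G|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $y_j$ be $G_j$ plus an independent centered Gaussian variable of variance $\tau^2$, and let $\pi$ be the law of $y\in\R^J$. Let $\psi_y$ be the normalization of $e^{-|G-y|^2/4\tau^2}\psi$. Then $|\psi_y|^2$ is the conditional law given $y$. The energy identity is the IMS formula. The mean conditional variance of $G_j$ is at most $\E(G_j-y_j)^2=\tau^2$. Finally $\Cov(G,Q)=\int(y-\E G)\,\E_{\psi_y}Q\,d\pi$, and \eqref{cov} follows from the Cauchy-Schwarz inequality.
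\end{proof}

\subsection{The radial operators}

The next two lemmas are proved in Appendix~\ref{tech}. Let $\mathfrak n(\varrho,e)$ be the number of zeros in $(0,\varrho)$ of the solution of $h_\ell f=ef$ that is regular at $0$. It equals the number of eigenvalues below $e$ of $h_\ell$ on $(0,\varrho)$ with Dirichlet conditions.

\begin{lemma}\label{count}
\textup{(a)} $\Tr P_\ell=\mathcal F_\ell+O(1)$.

\textup{(b)} For $\varrho\geq Z^{-1/3}$ and $\lambda>0$ we have $\mathfrak n(\varrho,\lambda)-\mathfrak n(\varrho,-\lambda)\lesssim1+\min\{\lambda\varrho^3,\lambda^{1/2}\varrho\}$.

\textup{(c)} $k\lesssim1+\lambda_{k,\ell}/\omega(\lambda_{k,\ell},\ell)$.
\end{lemma}

We define the \emph{cell} $\Omega_r=[r/2,2r]$ if $r>Z^{-1/3}$, and $\Omega_r=[0,2r]$ if $r=Z^{-1/3}$. The same symbol denotes the corresponding radial subset of $\R^3$.

\begin{lemma}\label{eigen}
Let $Z^{-1/3}\leq r\leq1$. For a real solution of $h_\ell f=ef$, regular at $0$, put $I_r(f)=\int_{\Omega_r}(f'^2+(\Phi+|e|)f^2)$.

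\textup{(a)} If $\int_0^{4r}f^2\leq1$, then $I_r(f)\lesssim r^{-4}+|e|$.

\textup{(b)} If $f$ is a normalized eigenfunction with $e=-\lambda<0$, and $\omega=\omega(\lambda,\ell)$ satisfies $r^3\omega\leq c$, then $I_r(f)\lesssim\omega/r$.
\end{lemma}

\section{Near the nucleus}\label{near}

At distances up to order $Z^{-1/3}$ the screening estimate follows from the total energy.

\begin{lemma}\label{global}
Every state satisfies, with $\delta=\delta(\psi)$,
\[
\E\sum_i|x_i|^{-1}\lesssim Z^{4/3}+\delta/Z,\qquad\E\big[\|\sigma\|_C^2+W_0\big]\lesssim Z^{5/3}+\delta .
\]
In particular $a_r+b_r\lesssim Z^{5/3}+\delta$ for all $r>0$.
\end{lemma}

\begin{proof}
Dropping the repulsion gives $H_N-Z\sum|x_i|^{-1}\geq-CZ^{7/3}$ for $N\leq Z+1$. Since $E_*\leq0$, the first bound follows. By \eqref{newton} and $\Phi^{1/2}\leq Z^{1/3}|x|^{-1}+Z^{2/3}$,
\[
H_N\geq-\Tr[h]_--\tfrac12\|\rt\|_C^2+\tfrac12\|\sigma\|_C^2+W_0-C\sum_i\big(Z^{1/3}|x_i|^{-1}+Z^{2/3}\big).
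\]
Now use $E_*\leq E(Z)$ and Theorem~\ref{energy}. The last claim follows from \eqref{coul} and convexity.
\end{proof}

\section{The exterior region}\label{ext}

In this section we prove Theorem~\ref{main}. Until the final step, $M$ is a large number, $0<R\leq M^{-2}$, and we assume that
\begin{equation}\label{hyp}
a_r(\psi)\leq MD_r(\psi)\quad\text{for all states $\psi$ and all }r\leq R.
\end{equation}

This controls the number of exterior electrons. Since $\int\bar\sigma=N-Z\leq1$,
\[
\E N_{4r}\leq\int\theta_r\bar n\leq\int\theta_r\rt+1+\frac1{4\pi}\int\nabla\theta_r\cdot\nabla\bar U\lesssim r^{-3}+(ra_r)^{1/2}.
\]
As $M\leq r^{-2}$, we obtain
\begin{equation}\label{number}
\E N_r\lesssim r^2D_r\qquad(r\leq R),
\end{equation}
with a constant that does not depend on $M$.

\subsection{Exchanging electrons with a reservoir}\label{reservoir}

Let $L\geq2$. Let $\eta_1\geq0$ be smooth and radial, zero for $|x|\leq1/L$, constant for $|x|\geq2$, and such that $[\eta_1]\leq\frac12$. Put
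\[
\eta=\eta_1(\cdot/R),\qquad w=\eta^2,\qquad r=R/(16L),\qquad D=D_R(\psi),
\]
and assume $r\geq Z^{-1/3}$. Let $v$ be real and smooth, with
\begin{equation}\label{v}
\supp v\subset\{R/(2L)\leq|x|\leq4R\},\qquad|\partial^\alpha v|\leq C_\alpha M^{1/2}R^{-3-|\alpha|}.
\end{equation}
Constants $C'$ may depend on $L$ and $\eta_1$. Constants $C''$ may depend in addition on the $C_\alpha$. Neither depends on $M$, $R$, $Z$ or $\psi$. We assume $M\geq C''$, so that in particular $|v|\leq\Phi/2$.

\begin{lemma}\label{res}
There is a finite rank operator $0\leq\gamma_0\leq1$ with density $\rho_0$ such that
\[
\rho_0\leq C''|x|^{-6},\qquad|\rho_0-\rt-\chi v|\leq C''|x|^{-5}\qquad\text{on }\supp\eta,
\]
and such that the one-particle density matrix $\gamma$ of any state satisfies
\[
\Tr[h\eta\gamma\eta]-\Tr[h\eta\gamma_0\eta]\geq-\tfrac12\int w\chi v^2-C''M^{1/2}D .
\]
\end{lemma}

\begin{proof}
Take a smooth dyadic partition $\sum_{j\geq0}\xi_j^2=1$, with $\xi_0$ supported in $|x|\geq\frac12$ and $\xi_j$ in $2^{-j-1}\leq|x|\leq2^{-j+1}$. Only the finitely many $j$ with $\xi_j\eta\neq0$ are used. For $j\geq1$ let $A_j=-\Delta-(\Phi+v)\zeta(2^jx)$, where $\zeta$ is a fixed cutoff equal to $1$ for $\frac14\leq|x|\leq4$ and supported in $\frac18\leq|x|\leq8$. After scaling, $2^{-4j}A_j$ satisfies the hypotheses of Theorem~\ref{weyl} with $\hbar=2^{-j}$. In the original units the error is $C''2^{5j}$, both for the trace and for the density.

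Put $\gamma_0=\sum_{j\geq1}\xi_j1(A_j<0)\xi_j$. Then $|\rho_0-p'(\Phi+v)|\leq C''|x|^{-5}$ on $\supp\eta$, and $\rho_0=0$ for $|x|\geq1$. For $f=\xi_j\eta$ and $\Pi=1(A_j<0)$ we have
\[
\Tr[A_jf\Pi f]=-\Tr(f^2[A_j]_-)+\int|\nabla f|^2\rho_\Pi .
\]
Since $h=A_j+v$ on $\supp f$, summation over $j$ gives
\[
\Tr[h\eta\gamma_0\eta]\leq\int w\big(vp'(\Phi+v)-p(\Phi+v)\big)+C''M^{1/2}R^{-5}.
\]

For a lower bound we use the operators $A_j$ with $v=0$. Since $0\leq\gamma\leq1$, we have $\Tr[A_jf\gamma f]\geq-\Tr(f^2[A_j]_-)$. The term $j=0$ is at least $-C$ by the Lieb-Thirring inequality, and the IMS error is at most $Cr^{-2}\E N_r$. By \eqref{number},
\[
\Tr[h\eta\gamma\eta]\geq-\int wp(\Phi)-C'D .
\]
Finally expand $p$ around $\Phi$. The remainders are $C''MR^{-4}$ in the density and $C''M^{3/2}R^{-4}$ in the energy. Both are at most $C''R^{-5}$.
\end{proof}

The mean field will enter through
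\[
\mathcal P(v)=\int w\bar\sigma\bar U-\int w\chi\big(v\bar U+\tfrac12v^2\big)-\|w(\bar\sigma-\chi v)\|_C^2,
\]
and the slowly varying fluctuations through
\[
\cV(\psi)=R^{-2}\,\E\int_{|x|<4R}V_{\theta_r\sigma'}^2 .
\]

\begin{lemma}\label{glue}
Every state satisfies
\[
\mathcal P(v)+\tfrac12\E\|\eta\sigma'\|_C^2+\E\sum_{i<j}w(x_i)W_{ij}\leq C''M^{1/2}D+C'\big((MD\cV)^{1/2}+\cV+Rb_r\big).
\]
\end{lemma}

\begin{proof}
\textit{Step I. The trial state.} Let $\tilde a$ be the annihilation operators of a second species of fermions, anticommuting with the first. Put this species in the gauge invariant quasi-free state with density matrix $\gamma_0$. The operators $a(\sqrt{1-w}\,f)+\tilde a(\eta f)$ satisfy the canonical anticommutation relations. Restricted to them, the product of $\psi$ with the quasi-free state is a mixed state on Fock space. Its energy is therefore at least $E_*$.

Its density matrix is $\sqrt{1-w}\,\gamma\sqrt{1-w}+\eta\gamma_0\eta$. With $w_i=w(x_i)$, its repulsion energy is
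\[
\E\Big[\sum_{i<j}\frac{(1-w_i)(1-w_j)}{|x_i-x_j|}+\sum_i(1-w_i)V_{w\rho_0}(x_i)\Big]+\tfrac12\|w\rho_0\|_C^2
\]
minus two exchange terms. These are positive multiples of integrals $\iint\operatorname{tr}_{\C^2}[A(x,y)B(y,x)]\,|x-y|^{-1}$ with operators $A,B\geq0$. They are nonnegative because the Coulomb kernel is positive definite, and we drop them.

We subtract the resulting energy from that of $\psi$ and write $Z/|x|=\Phi+V_{\rt}$. By the IMS formula and \eqref{number},
\begin{align*}
\delta(\psi)\geq{}&\Tr[h\eta\gamma\eta]-\Tr[h\eta\gamma_0\eta]-C'D+\langle w\rho_0,\rt\rangle-\tfrac12\|w\rho_0\|_C^2\\
&+\E\Big[\sum_{i<j}\frac{w_i+w_j-w_iw_j}{|x_i-x_j|}-\sum_i(1-w_i)V_{w\rho_0}(x_i)-\sum_iw_iV_{\rt}(x_i)\Big].
\end{align*}
Put $m=\sum_iw_i\mu_{x_i}$ and $\nu=m-w\rho_0$. We replace the point charges by smeared ones and add the diagonal terms to the double sum. By \eqref{newton} this costs at most $C''R^{-2}N_r$. Since $w_i+w_j-w_iw_j\geq w_i$, Lemma~\ref{res} gives
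\begin{equation}\label{basic}
\E\Big[\langle\nu,\sigma\rangle-\tfrac12\|\nu\|_C^2+\sum_{i<j}w_iW_{ij}\Big]-\tfrac12\int w\chi v^2\leq C''M^{1/2}D .
\end{equation}

We have $\nu=w(\sigma-\chi v)+\nu_1+\nu_2$, where $\nu_1=m-wn$ and $\nu_2$ is deterministic with $\|\nu_2\|_C^2\leq C''R^{-5}$. Only electrons with $15r\leq|x_i|\leq3R$ contribute to $\nu_1$, and for them $R^2/C'\leq s(x_i)\leq R^2$. By the Poincar\'e inequality and the symmetry of the ball,
\[
\Big|\int\mu_{x_i}(w_i-w)u\Big|\leq C'R^3\int\mu_{x_i}\big(|\nabla u|+|u|/|x|\big).
\]
Hardy's inequality and \eqref{pairs} now yield
\begin{equation}\label{nu1}
\E\|\nu_1\|_C^2\leq C'\E(N_r+R^2W_r)\leq C'R^2(D+b_r).
\end{equation}
As $RM\leq1$, it follows that $(MD\,\E\|\nu_1\|_C^2)^{1/2}\leq C'(D+Rb_r)$.

We split $\E[\langle\nu,\sigma\rangle-\frac12\|\nu\|_C^2]$ into the three terms treated below.

\smallskip
\textit{Step II. The mean.} On the supports of $\nu_1$ and $\nu_2$ we have $\bar U=\theta_r\bar U$, and $\|\nabla(\theta_r\bar U)\|_2^2\lesssim a_r\leq C'MD$. Hence
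\[
\langle\bar\nu,\bar\sigma\rangle-\tfrac12\|\bar\nu\|_C^2-\tfrac12\int w\chi v^2\geq\mathcal P(v)-C''M^{1/2}D-C'Rb_r .
\]

\textit{Step III. Exterior fluctuations.} Let $f=\theta_r\sigma'$ and $u=V_f$, so that $\nu'=wf+\nu_1'$ and $\eta f=\eta\sigma'$. For $g=\eta$ or $g=w$ we have $V_{gf}=gu+T_gu$, where
\[
-\Delta T_gu=2\operatorname{div}(u\nabla g)-u\Delta g .
\]
The right side is supported in $|x|\leq2R$, so $\E\|\nabla T_gu\|_2^2\leq C'\cV$. Now $\langle wf,f\rangle=\|\eta f\|_C^2-\int\eta f\,T_\eta u$, while $\|wf\|_C\leq\frac12\|\eta f\|_C$ and $\E\|f\|_C^2\leq b_r$. With \eqref{nu1} we get
\[
\E\big[\langle\nu',\theta_r\sigma'\rangle-\tfrac12\|\nu'\|_C^2\big]\geq\tfrac12\E\|\eta\sigma'\|_C^2-C'(\cV+D+Rb_r).
\]

\textit{Step IV. Correlation with the interior.} The function $V_{\nu'}=V_{m'}$ is harmonic in $|x|<15r$. Expanding it in real spherical harmonics $Y_\alpha$, of degree $l$, we find
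\[
\E\langle\nu',(1-\theta_r)\sigma'\rangle=\sum_\alpha\Cov(F_\alpha,Q_\alpha),
\]
where
\[
F_\alpha=\sum_iw_i\int_{S^2}\frac{Y_\alpha(\hat x)\,d\hat x}{|8r\hat x-x_i|},\qquad Q_\alpha=\int(1-\theta_r)\Big(\frac{|x|}{8r}\Big)^lY_\alpha\,\sigma .
\]
We have no useful bound on $\Var Q_\alpha$, but \eqref{cov} needs only its means. Write $\bar\sigma=-\Delta\bar U/4\pi$ and integrate by parts twice. Only the shell $r\leq|x|\leq2r$ contributes. So for every state $\varphi$,
\[
(\E_\varphi Q_\alpha)^2\lesssim(l+1)^216^{-l}ra_r(\varphi)\leq C'(l+1)^216^{-l}RM\big(R^{-5}+\delta(\varphi)\big).
\]
In $|x|<15r$ we have $V_{\nu'}=T_wu+V_{\nu_1'}$. The mean value property and Hardy's inequality give $\Var F_\alpha\leq C'R^{-1}(\cV+\E\|\nu_1\|_C^2)$. Also $\E|\nabla F_\alpha|^2\leq C'R^{-4}\E N_r$. By \eqref{cov} with $\tau=1/R$,
\begin{align*}
\sum_\alpha|\Cov(F_\alpha,Q_\alpha)|&\leq C'(MD)^{1/2}\big(\cV+\E\|\nu_1\|_C^2+R^{-1}\big)^{1/2}\\
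&\leq C'\big((MD\cV)^{1/2}+D+Rb_r\big).
\end{align*}
Inserting Steps II--IV into \eqref{basic} proves the lemma.
\end{proof}

\subsection{Estimate on the fluctuations}

Up to a small error, $\cV$ involves only finitely many observables. Let $u_j$ be the normalized real Neumann eigenfunctions of the ball $\{|x|<4R\}$, extended by zero, and put
\[
G_j=R^{-1}\int u_jV_{\theta_r\sigma}=R^{-1}\int\sigma\,\theta_rV_{u_j}.
\]
For every $\eps>0$ there is $J=J(\eps)$ such that all states satisfy
\begin{equation}\label{modes}
\cV\leq\eps b_r+\sum_{j\leq J}\Var G_j .
\end{equation}
For $j\leq J$ we have $|\nabla(\theta_rV_{u_j})|\leq C_{\eps,L}R^{-1/2}$. Thus \eqref{number} and \eqref{coul} give
\begin{equation}\label{G}
\E|\nabla G_j|^2\leq C_{\eps,L}R^{-1}D,\qquad(\E G_j)^2\lesssim\|\theta_r\bar\sigma\|_C^2\lesssim a_r .
\end{equation}

\begin{lemma}\label{fluct}
If \eqref{hyp} holds and $M$ exceeds a universal constant, then $b_R\lesssim MD_R$ for all states.
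\end{lemma}

\begin{proof}
For $R<32Z^{-1/3}$ this follows from Lemma~\ref{global}. Otherwise apply Lemma~\ref{glue} with $L=2$, $v=0$ and $\eta_1(x)=c\,\theta(2x)$. Then $r=R/32$. By \eqref{coul} we have $|\mathcal P(0)|+\|\theta_R\bar\sigma\|_C^2\lesssim a_r$ and $\|\theta_R\sigma'\|_C\lesssim\|\eta\sigma'\|_C$. Hence
\[
b_R\lesssim MD+\cV+Rb_r .
\]
Next use \eqref{cov} with $G=Q=G_j$ and $\tau^2=R^{-3}$. By \eqref{G} it gives $(\Var G_j)^2\leq C_\eps M(\Var G_j+R^{-3})D$, so $\Var G_j\leq C_\eps MD$. Choose $\eps$ small in \eqref{modes} and recall that $R\leq M^{-2}$. We obtain
\[
b_R\leq CMD_R+32^{-6}b_{R/32}.
\]
Hypothesis \eqref{hyp} remains true for smaller $R$, and $D_{R/32}\leq32^5D_R$. We may therefore iterate until the radius is below $32Z^{-1/3}$, and the resulting series is geometric.
\end{proof}

\subsection{The iteration and proof of Theorem~\ref{main}}

\begin{lemma}[Iterative step]\label{step}
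There are universal constants $K,M_1$ with the following property. Suppose that $M\geq M_1$, $KZ^{-1/3}\leq R\leq M^{-2}$, and \eqref{hyp} holds. Then every state with $\delta(\psi)\leq R^{-5}$ satisfies $a_R(\psi)\leq\frac1{32}MR^{-5}$.
\end{lemma}

\begin{proof}
We shall choose $L$, then $\eps\in(0,1)$, and then $M_1$. Given $L$, by \eqref{nine} we can take $K$ so large that $r=R/(16L)\geq Z^{-1/3}$ and
\begin{equation}\label{eight}
2\pi|x|^2\chi(x)\geq8\qquad\text{for }|x|\geq R/L .
\end{equation}
Fix a smooth nondecreasing function $\phi$ on $(0,\infty)$ that equals $t^{11/4}$ for $t\leq1$, is constant for $t\geq2$, and satisfies $t\phi'\leq\frac{11}4\phi$. Let $\eta_1(x)=\vartheta\,\theta(Lx)\phi(|x|)$ with a small universal $\vartheta>0$. Then $[\eta_1]\lesssim\vartheta$, uniformly in $L$. The exponent is chosen so that $(11/4)^2<8$ and $2\cdot\frac{11}4>5$.

\smallskip
\textit{Step I. A lower bound on $\mathcal P$.} In this step we consider any state $\varphi$ with $\delta(\varphi)\leq L^5R^{-5}$. Let $0\leq\zeta\leq1$ be a cutoff equal to $1$ on $\{R/L\leq|x|\leq2R\}$ and supported as in \eqref{v}. Let $v=-\zeta\widetilde U$, where $\widetilde U$ is the mollification of $\bar U$ at length $\eps r$. By \eqref{hyp} and Hardy's inequality, \eqref{v} holds with $C_\alpha$ depending only on $\alpha$, $L$ and $\eps$. Moreover $\|v+\zeta\bar U\|_2\lesssim\eps ra_r^{1/2}$. Put
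\[
X=\|\nabla(\eta\bar U)\|_2^2,\qquad\mathcal R=CL^{-11/2}a_{R/L}+C'\eps a_r .
\]
We have $4\pi\int w\bar\sigma\bar U=X-\int|\nabla\eta|^2\bar U^2$. Here $|x||\nabla\eta|\leq\frac{11}4\eta$ for $|x|\geq2R/L$, and $|x||\nabla\eta|\lesssim L^{-11/4}$ elsewhere. With \eqref{eight} we find
\begin{align*}
4\pi\int w\bar\sigma\bar U&\geq X-\Big(\frac{11}4\Big)^2\int_{|x|<2R}\frac{w\bar U^2}{|x|^2}-\mathcal R,\\
-4\pi\int w\chi\big(v\bar U+\tfrac12v^2\big)&\geq8\int_{|x|<2R}\frac{w\bar U^2}{|x|^2}-\mathcal R .
\end{align*}
Hardy's inequality and \eqref{coul} give
\[
\vartheta^2a_R\leq\|\eta\nabla\bar U\|_2^2\lesssim X+\mathcal R,\qquad\|w(\bar\sigma-\chi v)\|_C^2\lesssim\vartheta^2(X+\mathcal R).
\]
We fix $\vartheta$ so small that $\mathcal P(v)\geq X/(8\pi)-C\mathcal R$. By \eqref{hyp}, $a_{R/L}\leq ML^5R^{-5}$. Lemma~\ref{glue} therefore gives
\begin{equation}\label{typical}
\begin{split}
a_R(\varphi)\leq{}&\big(CL^{-1/2}+C'\eps+C''M^{-1/2}\big)MR^{-5}\\
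&+C'\big((MR^{-5}\cV(\varphi))^{1/2}+\cV(\varphi)+Rb_r(\varphi)\big).
\end{split}
\end{equation}
Here $C'$ depends only on $L$, and $C''$ only on $L$ and $\eps$.

\smallskip
\textit{Step II. Removing the slow fluctuations.} Apply Lemma~\ref{obs} to $\psi$ and $G_1,\dots,G_J$, with $\tau^2=R^{-3}$. By \eqref{G} we have $\int\delta(\psi_y)\,d\pi\leq2R^{-5}$ if $M_1$ is large. Since $b_r$ is linear in $|\psi|^2$, Lemma~\ref{fluct} and \eqref{modes} give
\[
\int b_r(\psi_y)\,d\pi\leq C'MR^{-5},\qquad\int\cV(\psi_y)\,d\pi\leq C'\eps MR^{-5}+JR^{-3}.
\]
If $\delta(\psi_y)\leq L^5R^{-5}$ we use \eqref{typical}. Otherwise \eqref{hyp} gives
\[
a_R(\psi_y)^{1/2}\leq M^{1/2}(R/L)^{5/2}\delta(\psi_y).
\]
The mean potential of $\psi$ is the average of those of the $\psi_y$. Hence
\begin{align*}
a_R(\psi)^{1/2}&\leq\int a_R(\psi_y)^{1/2}d\pi\\
&\leq(MR^{-5})^{1/2}\Big[2L^{-5/2}+\big(CL^{-1/2}+C'\eps^{1/2}+C''M^{-1/2}\big)^{1/2}\Big].
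\end{align*}
Choosing $L$, $\eps$ and $M_1$ in this order makes the bracket smaller than $32^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{global} we can fix a universal $M\geq M_1$ such that
\begin{equation}\label{ind}
a_r\leq\tfrac1{32}MD_r\quad\text{for all states}
\end{equation}
whenever $r\leq KZ^{-1/3}$. Let $R_0=M^{-2}$.

Suppose that \eqref{ind} holds for all $r\leq r_1$, where $r_1\geq KZ^{-1/3}$, and let $r_2=\min\{2r_1,R_0\}$. Since $a_r\leq a_{r/2}$ and $D_{r/2}\leq32D_r$, hypothesis \eqref{hyp} holds for every $R\leq r_2$. By Lemma~\ref{step}, the inequality in \eqref{ind} holds for $r\leq r_2$ provided $\delta(\psi)\leq r^{-5}$. If $\delta(\psi)>r^{-5}$, apply it at the smaller radius $\delta(\psi)^{-1/5}$ and use the monotonicity of $a_r$. So \eqref{ind} holds for all $r\leq r_2$, and by induction for all $r\leq R_0$. Lemma~\ref{fluct} and \eqref{number} complete the proof.
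\end{proof}

\section{Adding and removing an electron}\label{addremove}

We return to the ground state $\Psi$, whose density we call $\rho$. By Theorem~\ref{energy}, $D_r(\Psi)\lesssim r^{-5}$ for $r\leq1$. The next result says that localized approximate eigenfunctions of $h$ are occupied at negative energy and empty at positive energy.

\begin{proposition}\label{local}
There is a universal $R_1\in(0,R_0]$ with the following property. Let $Z^{-1/3}\leq r\leq R_1$ and $\lambda>0$. Let $u$ be supported in $\Omega_r$ and generate orbitals in $H^2(\R^3;\C^2)$. Then
\begin{align*}
\lambda^2(u,(1-\gamma_\ell)u)&\lesssim\|(h_\ell+\lambda)u\|^2+r^{-2}\int\big(|u'|^2+(\Phi+\lambda)|u|^2\big),\\
\lambda^2(u,\gamma_\ell u)&\lesssim\|(h_\ell-\lambda)u\|^2+r^{-2}\int\big(|u'|^2+(\Phi+\lambda)|u|^2\big).
\end{align*}
\end{proposition}

\begin{proof}
Put $U_{\rm in}=V_{(1-\theta_{r/16})\sigma}$ if $r>Z^{-1/3}$, and $U_{\rm in}=0$ if $r=Z^{-1/3}$. Define multiplication operators on Fock space by
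\[
\mathcal U(x)=\sum_i\frac1{|x-x_i|}-V_{\rt}(x)-U_{\rm in}(x).
\]
For $g\in H^2$ supported in $\Omega_r$ let $B=\int g(x)a^*(x)\,\mathcal U(x)\,dx$. Spin sums are implicit. We have
\begin{equation}\label{eom}
[H,a^*(g)]=a^*(hg)+B+\int g(x)a^*(x)U_{\rm in}(x)\,dx .
\end{equation}
For $x,y\in\Omega_r$ the operator $U_{\rm in}(x)$ commutes with $a(y)$, and
\[
\mathcal U(x)a(y)=a(y)\big(\mathcal U(x)-|x-y|^{-1}\big).
\]

\textit{Step I. The norm of $B\Psi$ and $B^*\Psi$.} As in the second moment sum rule for the one-particle Green function, we compute an anticommutator. The last relation gives
\begin{align*}
B^*B+BB^*=\int|g|^2\mathcal U^2+\iint\overline{g(x)}g(y)\Big[&\frac{a^*(y)a(x)}{|x-y|^2}\\
&-\frac{\mathcal U(x)a^*(y)a(x)+a^*(y)a(x)\mathcal U(y)}{|x-y|}\Big]dx\,dy .
\end{align*}
All expectations in $\Psi$ converge absolutely by Hardy's inequality. Let $g_y=g/|\cdot-y|$ and
\[
\Sigma_1=\int|g|^2\,\E\,\mathcal U^2,\qquad\Sigma_2=\int_{\Omega_r}\rho(y)\|g_y\|^2dy .
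\]
The expectation of the first term in the double integral is at most $\Sigma_2$, by the Cauchy-Schwarz inequality. The other two give
\[
-2\operatorname{Re}\int g(y)\big(a(y)\Psi,\,a(g_y)\,\mathcal U(y)\Psi\big)\,dy .
\]
This is at most $2(\Sigma_1\Sigma_2)^{1/2}$, because $\|a(g_y)\|=\|g_y\|$. Thus
\begin{equation}\label{B}
\|B\Psi\|^2+\|B^*\Psi\|^2\leq2(\Sigma_1+\Sigma_2).
\end{equation}
The right side depends only on $|g|$.

\smallskip
\textit{Step II. The average over the subshell.} We claim that
\begin{equation}\label{av}
\Av(\Sigma_1+\Sigma_2)+r^{-6}\|u\|^2\lesssim r^{-2}\int\big(|u'|^2+\Phi|u|^2\big).
\end{equation}
Recall that $\Av|g(x)|^2=|u(t)|^2/(4\pi t^2)$ with $t=|x|$. On $\Omega_r$ we have $\Phi\gtrsim r^{-3}/t\gtrsim r^{-4}$, which takes care of the last term on the left. The bounds on $\Psi$ used below come from Theorem~\ref{main} if $r>Z^{-1/3}$, and from Lemma~\ref{global} if $r=Z^{-1/3}$.

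Since $\int|x|^{-2}|x-y|^{-2}dx=\pi^3/|y|$,
\[
\Av\Sigma_2\lesssim\|u\|_\infty^2\int_{\Omega_r}\frac{\rho(y)}{|y|}\,dy\lesssim r^{-4}\|u\|\,\|u'\| .
\]

For $\Sigma_1$ write $\mathcal U=(U-U_{\rm in})+S$, where $0\leq S(x)\leq\sum_i1_{B_{x_i}}(x)|x-x_i|^{-1}$. We have $\E\|\nabla(U-U_{\rm in})\|_2^2\lesssim r^{-5}$. Every $V\in\dot H^1$ satisfies $t\int_{S^2}V(t\hat x)^2d\hat x\leq\|\nabla V\|_2^2$. So $U-U_{\rm in}$ contributes at most $Cr^{-5}\int|u|^2/t$.

Now consider a dyadic shell $\varrho\leq|x|\leq2\varrho$ in $\Omega_r$. On $\varrho/2\leq|x|\leq4\varrho$ we have, in the notation of \eqref{pairs},
\[
s_0^2\lesssim\varrho r^3,\qquad\E\widetilde N\lesssim\varrho r^{-4},\qquad\E\widetilde W\lesssim r^{-5}.
\]
The integral of $\E S^2$ over the shell is therefore at most $Cs_0\E(\widetilde N+s_0\widetilde W)\lesssim\varrho r^{-2}$. So $S$ contributes at most
\[
Cr^{-2}\sum_\varrho\varrho^{-1}\sup_{[\varrho,2\varrho]}|u|^2\lesssim r^{-2}\int\big(|u'|^2+t^{-2}|u|^2\big)\lesssim r^{-2}\|u'\|^2 .
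\]
This proves \eqref{av}.

\smallskip
\textit{Step III. The field of the inner electrons.} Let $A(g)=a^*(g)\Psi$ with the upper signs below, or $A(g)=a(g)\Psi$ with the lower signs. Put
\[
\cK=\|(h\pm\lambda)g\|+(\Sigma_1+\Sigma_2)^{1/2}+r^{-3}\|g\| .
\]
In view of \eqref{av} it suffices to prove
\begin{equation}\label{goal}
\lambda\|A(g)\|\lesssim\cK+(\lambda/r)^{1/2}\|g\| .
\end{equation}
Apply \eqref{eom}, or its adjoint, to $\Psi$. If $U_{\rm in}=0$, then \eqref{B} and $\delta(\Psi)\lesssim1$ give $\|(H-E_*+\lambda)A(g)\|\lesssim\cK$, and \eqref{goal} follows from $H\geq E_*$. We may thus assume $r>Z^{-1/3}$.

Multiply $U_{\rm in}$ by a smooth cutoff that equals $1$ on $\Omega_r$ and is supported in $r/4<|x|<3r$. Expanding in a Fourier series on $[-4r,4r]^3$ we get, on $\Omega_r$,
\[
U_{\rm in}(x)=\sum_qQ_qe^{iq\cdot x},\qquad q\in\tfrac\pi{4r}\mathbb Z^3 .
\]
The $Q_q$ are bounded functions of the inner electrons. For any state $\varphi$ and $|x|>r/4$,
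\[
\E_\varphi U_{\rm in}(x)=-\frac1{4\pi}\int\Delta_y\Big(\frac{1-\theta_{r/16}(y)}{|x-y|}\Big)\,\E_\varphi U(y)\,dy .
\]
The integrand is supported in $r/16\leq|y|\leq r/8$. Theorem~\ref{main} therefore yields
\[
|\E_\varphi Q_q|\lesssim(1+r|q|)^{-5}r^{-1/2}D_r(\varphi)^{1/2}.
\]
Let $\Lambda=\lambda+r^{-5}$ and $\|\varphi\|_\Lambda^2=(\varphi,(H-E_*+\Lambda)\varphi)$, and define $\|\cdot\|_\lambda$ in the same way. Then $D_r(\varphi)^{1/2}\leq\Lambda^{-1/2}\|\varphi\|_\Lambda^2$ for every state. By polarization, in the sectors with $Z\pm1$ electrons,
\begin{equation}\label{form}
|(\varphi_1,Q_q\varphi_2)|\lesssim(1+r|q|)^{-5}(r\Lambda)^{-1/2}\|\varphi_1\|_\Lambda\|\varphi_2\|_\Lambda .
\end{equation}

Let $A_q=A(e^{iq\cdot x}g)$ and $X=\sup_q\|A_q\|_\Lambda/(1+r|q|)$. This is finite, since the $H^1$ norm of $A_q$ grows at most linearly in $q$. We have
\begin{gather*}
\|(h\pm\lambda)e^{iq\cdot x}g\|\leq\cK+2|q|\,\|\nabla g\|+|q|^2\|g\|,\\
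\|\nabla g\|^2=(g,(h+\Phi)g)\lesssim\Lambda\|g\|^2+\cK\|g\| .
\end{gather*}
Take the scalar product of the equation for $A_q$ with $A_q$. Using $\|A_q\|\leq\|g\|$, \eqref{B}, \eqref{form} and $(r\Lambda)^{-1/2}\leq r^2$, we get
\[
\|A_q\|_\Lambda^2\lesssim(1+r|q|)^2\big(\Lambda\|g\|^2+\cK\|g\|\big)+r^2\|A_q\|_\Lambda\sum_{q'}\frac{\|A_{q+q'}\|_\Lambda}{(1+r|q'|)^5}.
\]
Hence $X^2\lesssim\Lambda\|g\|^2+\cK\|g\|+r^2X^2$. If $R_1$ is small the last term can be absorbed, and
\[
X\lesssim\Lambda^{1/2}\|g\|+\Lambda^{-1/2}\cK .
\]

Finally use the same scalar product for $q=0$, this time keeping $\|A_0\|$:
\[
\|A_0\|_\lambda^2\lesssim\cK\|A_0\|+(r\Lambda)^{-1/2}\|A_0\|_\Lambda X\leq\lambda^{-1/2}\|A_0\|_\lambda\big(\cK+r^{-1/2}X\big).
\]
So $\lambda\|A_0\|\lesssim\cK+r^{-1/2}X$, which implies \eqref{goal}.
\end{proof}

\section{Proofs of Theorems~\ref{shell}, \ref{hole} and \ref{fermi}}\label{proofs}

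For bounded $Z$ the three theorems are trivial, because $k$, $\lambda$, $\Tr\gamma_\ell$ and $\mathcal F_\ell$ are then bounded. So let $Z^{-1/3}\leq R_1$. Put $r_j=2^jZ^{-1/3}$ for $0\leq j\leq j_*$, where $R_1/2<r_{j_*}\leq R_1$. Choose a smooth dyadic partition
\[
\xi_\infty^2+\sum_{j=0}^{j_*}\xi_j^2=1
\]
of $\R_+$, with $\xi_j$ supported in $\Omega_{r_j}$ and $\xi_\infty$ in $[r_{j_*},\infty)$. If $h_\ell f=ef$ and $u=\xi_jf$ or $u=\xi_j^2f$, then with $r=r_j$
\begin{equation}\label{cut}
\|(h_\ell-e)u\|^2+r^{-2}\int\big(|u'|^2+(\Phi+|e|)|u|^2\big)\lesssim r^{-2}I_r(f).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{hole}]
Let $\omega=\omega(\lambda,\ell)\geq1$. We may assume that $\lambda/\omega$ exceeds a large universal constant. Put $\epsilon_j=\|(1-\gamma_\ell)^{1/2}\xi_j^2f\|$. By the triangle inequality it is enough to show that $\epsilon_\infty+\sum_j\epsilon_j\lesssim(\omega/\lambda)^{1/2}$.

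The trivial bound $\epsilon_j\leq\|\xi_j^2f\|$, Proposition~\ref{local} and \eqref{cut} give
\[
\epsilon_j^2\lesssim\min\{r_j^4,\ r_j^{-2}\lambda^{-2}\}\,I_{r_j}(f).
\]
If $r_j^3\omega\leq c$, then by Lemma~\ref{eigen}(b)
\[
\epsilon_j^2\lesssim\frac\omega\lambda\min\{\lambda r_j^3,\ (\lambda r_j^3)^{-1}\}.
\]
If $r_j^3\omega>c$, then $r_j^{-3}\lesssim\lambda$, and by Lemma~\ref{eigen}(a)
\[
\epsilon_j^2\lesssim r_j^{-6}\lambda^{-2}+r_j^{-2}\lambda^{-1}\lesssim\frac\omega\lambda\,(\omega r_j^3)^{-1}.
\]
In both ranges the $\epsilon_j$ are dominated by geometric series with sum $O((\omega/\lambda)^{1/2})$.

For $u=\xi_\infty^2f$ we have $(u,(h_\ell+\lambda)u)=\int|(\xi_\infty^2)'|^2f^2\lesssim1$, and $\Phi\leq\lambda/2$ on $\supp u$. Hence $\epsilon_\infty^2\leq\|u\|^2\lesssim1/\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{shell}]
By Theorem~\ref{hole} the empty fraction is at most $C\min\{1,\omega/\lambda_{k,\ell}\}$. By Lemma~\ref{count}(c) this is at most $C/k$.
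\end{proof}

\begin{proof}[Proof of Theorem~\ref{fermi}]
By Lemma~\ref{count}(a), $\Tr P_\ell\lesssim Z^{1/3}$. So Theorem~\ref{shell} gives
\[
\Tr[P_\ell(1-\gamma_\ell)]\lesssim\log(Z+1).
\]
Moreover
\[
\Tr[(1-P_\ell)\gamma_\ell]-\Tr[P_\ell(1-\gamma_\ell)]=\Tr\gamma_\ell-\Tr P_\ell .
\]
In view of Lemma~\ref{count}(a), it remains to bound the right side from above by $C\log(Z+1)$. By Theorem~\ref{main}, $\Tr[\xi_\infty\gamma_\ell\xi_\infty]\leq\E N_{r_{j_*}}\lesssim1$. As $j_*\lesssim\log Z$, it suffices to prove
\begin{equation}\label{cell}
\Tr[\xi_j\gamma_\ell\xi_j]\leq\Tr[\xi_jP_\ell\xi_j]+C .
\end{equation}

Let $r=r_j$. We compute both traces in the basis of Dirichlet eigenfunctions $f$ of $h_\ell$ on $(0,4r)$, with eigenvalues $e$. By Lemma~\ref{count}(b) only $O(1)$ of them have $|e|<r^{-3}$. For the others we claim that
\[
(\xi_jf,(\gamma_\ell-P_\ell)\xi_jf)\lesssim r^{-6}e^{-2}+r^{-2}|e|^{-1}.
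\]
For $e>0$ this follows from Proposition~\ref{local}, \eqref{cut} and Lemma~\ref{eigen}(a). For $e<0$ the left side is at most $\|(1-P_\ell)\xi_jf\|^2\leq e^{-2}\|(h_\ell-e)\xi_jf\|^2$, and we use the same two estimates. By Lemma~\ref{count}(b), the sum over these $f$ is at most a constant times
\[
\sum_{\lambda=2^ir^{-3},\ i\geq0}\big(\lambda r^3\cdot r^{-6}\lambda^{-2}+\lambda^{1/2}r\cdot r^{-2}\lambda^{-1}\big)\lesssim1 .
\]
This proves \eqref{cell}.
\end{proof}

\appendix
\section{Technical lemmas}\label{tech}

A dot denotes the derivative with respect to $z=\log t$. Put $\beta=-1-\dot\Phi/\Phi$. Since $t\Phi$ is positive, convex and tends to zero, $\beta>0$. The Thomas-Fermi equation reads
\[
\dot\beta=\beta+\beta^2-q,\qquad q=\tfrac4{3\pi}t^2\Phi^{1/2}.
\]
The function $q$ is increasing, analytic and not constant, and $\ddot\beta=(1+2\beta)\dot\beta-\dot q$. If $\dot\beta\leq0$ at some point, then $\dot\beta$ is negative and decreasing from there on, which contradicts $\beta>0$. So $\dot\beta>0$, and by the asymptotics of $\Phi$ the function $\beta$ runs from $0$ to $3$. Thus $\log(t^2\Phi)$, whose derivative is $1-\beta$, has a single critical point. It is a nondegenerate maximum at $t\asymp Z^{-1/3}$.

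\medskip
\noindent{\bf Proof of Lemma~\ref{count}.}
Let $\kappa=\ell+\frac12$, $\varrho\geq Z^{-1/3}$ and $|e|\leq c\varrho^{-4}$. The function $y=t^{-1/2}f$ solves
\[
\ddot y+(\cW-\kappa^2)y=0,\qquad\cW=t^2(\Phi+e).
\]
For $t\leq C\varrho$ the difference $\log\cW-\log(t^2\Phi)$ is small in $C^2$ if $c$ is small. On this range $\cW$ therefore has one maximum, of height $\cW_*$, it is monotone on each side, and
\begin{equation}\label{shape}
|\ddot\cW|\lesssim\cW,\qquad|\dot\cW|\asymp\cW(1-\cW/\cW_*)^{1/2}.
\end{equation}
We claim that
\begin{equation}\label{bs}
\mathfrak n(\varrho,e)=\frac1\pi\int_{-\infty}^{\log\varrho}[\cW-\kappa^2]_+^{1/2}dz+O(1).
\end{equation}

Put $Q=\cW-\kappa^2$. There are at most two zeros where $Q\leq0$, so we may assume that $Q_*=\cW_*-\kappa^2>0$. Let $d=(Q_*/\cW_*)^{1/2}$ and $\epsilon=(\kappa^2d)^{2/3}$. The set $\{0<Q\leq\epsilon\}$ consists of at most two intervals. By \eqref{shape} their length is
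\[
\lesssim\int_0^{\min\{\epsilon,Q_*\}}\frac{dx}{\kappa^2d\,(1-x/Q_*)^{1/2}}\lesssim\epsilon^{-1/2}.
\]
By Sturm comparison this set contributes $O(1)$ to both sides of \eqref{bs}. If $Q_*\leq2\epsilon$, the same argument covers all of $\{Q>0\}$.

So let $Q_*>2\epsilon$. Then $d^2\epsilon\gtrsim1$. This is clear if $d^2\geq\frac12$. Otherwise $Q_*\leq2\kappa^2d^2$, which gives $\kappa d^2\geq1$. On $\{Q>\epsilon\}$ we use the Liouville transformation and the Pr\"ufer angle. They show that the number of zeros differs from $\pi^{-1}\int Q^{1/2}$ by at most a constant times
\begin{align*}
1+\int\Big(\frac{|\ddot Q|}{Q^{3/2}}+\frac{\dot Q^2}{Q^{5/2}}\Big)dz&\lesssim1+\int_\epsilon^{Q_*}\Big(\frac{x^{-3/2}}{d(1-x/Q_*)^{1/2}}+\frac{d(\kappa^2+x)}{x^{5/2}}\Big)dx\\
&\lesssim1+(d^2\epsilon)^{-1/2}\lesssim1 .
\end{align*}
This proves \eqref{bs}. Taking $e=0$ and $\varrho\to\infty$ gives (a).

The $e$-derivative of the integral in \eqref{bs} is $\frac12\int_{Q>0}t^2Q^{-1/2}dz$. By \eqref{shape}, the integral of $(\cW/Q)^{1/2}1_{Q>0}$ over any unit interval is bounded. Also $t^2\cW^{-1/2}\lesssim(\varrho t)^{3/2}$. So the derivative is $O(\varrho^3)$, which proves (b) for $\lambda\leq c\varrho^{-4}$.

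For larger $\lambda$ let $\varrho_1=(c/\lambda)^{1/4}<\varrho$. On $[\varrho_1,\varrho)$ we have $\Phi+\lambda\lesssim\lambda$, so the solution with energy $\lambda$ has at most $C(1+\lambda^{1/2}\varrho)$ zeros there. If $\varrho_1\geq Z^{-1/3}$, we apply the case just proved on $(0,\varrho_1)$. If not, then $\Phi+\lambda\lesssim\varrho_1^{-3}/t$ on $(0,\varrho_1)$, and comparison with a Bessel function gives $\mathfrak n(\varrho_1,\lambda)\lesssim1+\varrho_1^{-1}\lesssim1+\lambda^{1/2}\varrho$. This proves (b).

For (c) let $\lambda=\lambda_{k,\ell}$ and $\varrho=C\omega^{-1/3}$. Then $k=\mathfrak n(\infty,0)-\mathfrak n(\infty,-\lambda)$. By (b) this is at most $C(1+\lambda/\omega)$ plus the number of zeros in $[\varrho,\infty)$ at energy zero. Recall that $\Phi\leq81\pi^2t^{-4}$. If $(\ell+1)^3\geq\omega/2$, then $t^2\Phi\leq\kappa^2$ on $[\varrho,\infty)$, and there is at most one such zero. Otherwise $\lambda^{3/4}\geq\omega/2$. Comparison with $t\sin(9\pi/t)$ then gives at most $C(1+\varrho^{-1})\lesssim1+\lambda/\omega$ zeros. \qed

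\medskip
\noindent{\bf Proof of Lemma~\ref{eigen}.}
Now let $Q=\Phi+e-\ell(\ell+1)t^{-2}$, so that $f''+Qf=0$. For a cutoff $\zeta$ and any smooth function $g$ we have
\begin{gather}
\int|(\zeta f)'|^2\leq\int\big(\zeta^2(\Phi+e)+\zeta'^2\big)f^2,\label{cacc}\\
\big[g(f'^2+Qf^2)-g'ff'+\tfrac12g''f^2\big]'=\big(2g'Q+gQ'+\tfrac12g'''\big)f^2 .\label{virial}
\end{gather}
Choose $t_0=c_0Z^{-1/3}$ with $c_0\leq\frac12$ such that $\beta\leq\frac12$ on $(0,t_0]$. With $g=t$, \eqref{virial} gives for $t\leq t_0$
\begin{equation}\label{poho}
\int_0^t\big(\tfrac12\Phi+2e\big)f^2\leq\big[t(f'^2+Qf^2)-ff'\big](t).
\end{equation}

(a) For $r>Z^{-1/3}$ the claim follows from \eqref{cacc}. For $r=Z^{-1/3}$ we average \eqref{poho} over $t\in[t_0/2,t_0]$ and estimate the right side by \eqref{cacc}. This gives $\int_0^{4r}\Phi f^2\lesssim r^{-4}+|e|$. Then \eqref{cacc}, with $\zeta=1$ on $[0,2r]$, bounds $\int f'^2$.

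(b) Let $b=c_1\omega^{-1/3}$ with a small $c_1$, and take $c=(c_1/4)^3$. Then $4r\leq b\leq c_1$ and $\omega<Z$. Hence $\lambda\leq c_1^4b^{-4}$ and $\ell+1\leq c_1/b$. On $[t_0,b]$ we therefore have $Q\asymp t^{-4}$, and $g=Q^{-1/2}$ satisfies $|g^{(j)}|\lesssim t^{2-j}$ for $j\leq3$.

Let $\mathcal I$ be the bracket on the left of \eqref{virial} for this $g$. Since $t\leq c_1$,
\[
\mathcal I\asymp t^2f'^2+t^{-2}f^2,\qquad|\mathcal I'|=\tfrac12|g'''|f^2\lesssim t\,\mathcal I .
\]
So all values of $\mathcal I$ on $[t_0,b]$ are comparable. By \eqref{cacc} its average over $[b/2,b]$ is $O(b^{-3})$. We conclude that $f'^2+\Phi f^2\lesssim\omega t^{-2}$ on $[t_0,b]$. As $\lambda\leq\Phi/8$ on $(0,b]$, this proves the claim for $r>Z^{-1/3}$.

For $r=Z^{-1/3}$ we also need the interval $(0,t_0)$. There \eqref{poho} gives $\int_0^{t_0}\Phi f^2\lesssim\omega/t_0$, and then $\int_0^{t_0}f'^2\leq(ff')(t_0)+\int_0^{t_0}\Phi f^2\lesssim\omega/t_0$. \qed

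\end{document}
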